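\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
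\newcommand{\cU}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\aff}[1]{\overline{#1}^{\mathrm{aff}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Braverman--Kazhdan Intertwiners for Reductive Groups]{Quasi-Classical and Quantum Braverman--Kazhdan Intertwiners for Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ and $Q$ be parabolic subgroups, with a common Levi subgroup $L$, of any connected complex reductive group $G$. We give a closed formula for a $G\times L^{\mathrm{ab}}$-equivariant Poisson isomorphism $\aff{T^*(G/[P,P])}\to\aff{T^*(G/[Q,Q])}$, and we quantize it to an isomorphism $D(G/[P,P])\to D(G/[Q,Q])$ of rings of differential operators. This extends and quantizes the theorem of Grantcharov and Slipper for $\SL_n$. The intertwiners are unique up to $L^{\mathrm{ab}}$, and they can always be normalized to satisfy the braid relations. The full Coxeter relations are governed by an explicit cohomology class, which vanishes in type $A$ but not for a certain parabolic subgroup of $\Spin_7$. We also compute the associated $b$-function, and we prove that $D(G/[P,P])$ is a simple Noetherian ring.
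\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\C$. To a parabolic subgroup $P$ one attaches the Braverman--Kazhdan space $X_P=G/[P,P]$. If $P$ is a Borel subgroup, the Weyl group acts on the ring $D(X_P)$ of differential operators and on the Poisson algebra $\C[T^*X_P]$. This is the Gelfand--Graev action \cite{BBP,GR,GK}. It is generated by partial Fourier transforms, which exist because each simple root fibers $X_P$ in punctured planes.

Over a local field, Braverman and Kazhdan \cite{BK} constructed unitary intertwiners $L^2(X_P)\to L^2(X_Q)$ for any two parabolic subgroups with a common Levi subgroup $L$. Algebraic counterparts have recently appeared in two settings. For $G=\SL_n$, Grantcharov and Slipper \cite{GS} used reflection functors on quiver varieties, following Wang \cite{Wang}, to obtain equivariant isomorphisms of varieties $\aff{T^*X_P}\simeq\aff{T^*X_Q}$ which satisfy Coxeter relations. They expect these isomorphisms to quantize. For $P$ maximal and $G$ not of type $E$ or $F$, Hsu \cite{Hsu} studied a Fourier transform of differential operators by means of archimedean harmonic analysis.

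We construct both the quasi-classical and the quantum intertwiners for every $G$ and every $L$. In this generality there is neither a quiver model nor a fibration in planes. Instead, we regard both algebras as modules over the polynomial ring $S=\Sym(\operatorname{Lie}L^{\mathrm{ab}})$. Over the fraction field of $S$, their weight spaces do not depend on $P$. A version of Gauss's lemma then shows that the $S$-lattices defined by $P$ and $Q$ in a given weight space are proportional. The factors of proportionality play the role of the normalizing factors of the analytic theory.

To state the results, let $\fz$ be the center of $\operatorname{Lie}L$. The roots outside $L$ cut out hyperplanes in $\fz$, called \emph{walls}, whose chambers correspond to the parabolic subgroups with Levi subgroup $L$. Each $T^*X_P$ contains $G/[L,L]\times\fz^{\reg}$ as a dense open subset, where $\fz^{\reg}$ is the complement of the walls. For each wall $H$ we fix a linear equation $\ell_H$. We also attach to $P$ and $H$ a cocharacter $\gamma_{P,H}$ of $L^{\mathrm{ab}}$, using an $\mathfrak{sl}_2$-triple through a Richardson element (Definition~\ref{gamma}).

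\begin{thm*}[Theorems~\ref{main} and~\ref{formula}]
Let $P$ and $Q$ have Levi subgroup $L$. The map
\[
(g,z)\longmapsto\Big(g\prod_{H\text{ separating }P\text{ and }Q}\gamma_{Q,H}(\ell_H(z)),\ z\Big)
\]
extends to a $G\times L^{\mathrm{ab}}$-equivariant Poisson isomorphism
\[
\Phi(P,Q):\aff{T^*X_P}\longrightarrow\aff{T^*X_Q}.
\]
One has $\gr D(X_P)=\C[T^*X_P]$, and $\Phi(P,Q)$ is the symbol of an equivariant algebra isomorphism
\[
\cF(P,Q):D(X_P)\longrightarrow D(X_Q).
\]
Both families are transitive. Up to the action of $L^{\mathrm{ab}}$, these are the only equivariant isomorphisms compatible with the classical, respectively quantum, moment maps.
\end{thm*}

The Coxeter relations of \cite{GS} say more than transitivity, because they are formulated after conjugating every parabolic subgroup to a standard one. They do not survive in general.

\begin{thm*}[Theorem~\ref{coxeter} and Proposition~\ref{spin}]
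The intertwiners between standard parabolic subgroups can be normalized so that the braid relations hold, and the remaining Coxeter relations hold up to explicit elements of order at most $2$ in $L^{\mathrm{ab}}$. These signs can be removed if and only if their class in $H^2(N_G(L)/L,L^{\mathrm{ab}})$ vanishes. The class vanishes if the moment map of $T^*(G/P)$ has odd degree, in particular in type $A$. It does not vanish for the Levi subgroup of $\Spin_7$ attached to a long simple root.
\end{thm*}

The intertwiners place all the commutative algebras $\C[X_Q]$ inside $D(X_P)$. Contracting functions on $X_P$ against functions on $X_{P^{\op}}$ produces an element of $S$, the $b$-function. Theorem~\ref{bfunction} gives a formula for it. The location of its zeros has the following consequence.

\begin{thm*}[Theorem~\ref{structure}]
The ring $D(X_P)$ is a simple Noetherian domain. It is generated by $\operatorname{Lie}(G\times L^{\mathrm{ab}})$ and the subalgebras $\C[X_Q]$. A module which localizes to zero on every $X_Q$ is zero.
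\end{thm*}

In Section~\ref{noniso} we deduce that arbitrarily many nonisomorphic normal affine varieties can share one ring of differential operators. Levasseur, Smith and Stafford \cite{LSS} found pairs of such varieties, and \cite{GS} proposed Braverman--Kazhdan spaces as a source of further examples.

We finish by describing the closest earlier work. Fu and Liu \cite{FL} proved that $\C[T^*X_P]$ is finitely generated and has symplectic singularities. Namikawa \cite{Na} studied the flops relating the varieties $T^*(G/P)$ and their deformations. A single weight space of $D(X_P)$ is a translation bimodule for $T^*(G/P)$, and the independence of such bimodules from the choice of a symplectic resolution appears in \cite{BPW,Lo}. Here we compare the whole algebras, by a direct argument which does not use those results.

For a Borel subgroup, the structure theory of $D(X_P)$ is due to Bezrukavnikov--Braverman--Positselskii \cite{BBP}, Levasseur--Stafford \cite{LS} and Ginzburg--Riche \cite{GR}. Hsu \cite{Hsu} treats the corresponding statements in the maximal case described above; we do not rely on his results, and Section~\ref{quadric} points out a difference in normalization. The use of $b$-functions without a common zero comes from \cite{BBP,LS}. The $b$-function itself was computed by Kashiwara \cite{Kas} for Borel subgroups. Parabolic analogues were studied by Gyoja \cite{Gy} and by Kamita \cite{Kam}, who settled the case of an abelian nilradical. Finally, Wei and Yu \cite{WY} have constructed an action of $N_G(L)/L$ on a different algebra, a partial Whittaker reduction of $D(G)$. Our results are algebraic, and we prove nothing about operators on $L^2$.

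\section{Intertwiners for Braverman--Kazhdan Spaces}

Fix a Levi subgroup $L\subset G$ and a maximal torus $T\subset L$. Put
\[
L'=[L,L],\quad A=L/L',\quad \Lambda=X^*(A),\quad \fz=\fa^*=\Lambda\otimes\C,\quad S=\C[\fz],\quad K=\C(\fz).
\]
Choose a nondegenerate invariant form on $\fg$ which is positive definite on $X_*(T)$. It identifies $\fg^*$ with $\fg$, and $\fz$ with the center of $\operatorname{Lie}L$. Choose positive roots $\Sigma_L^+$ for $L$, with half-sum $\rho_L$.

Let $\cP(L)$ be the set of parabolic subgroups with Levi subgroup $L$. For $P\in\cP(L)$, let $\Sigma_P$ be the set of roots of the nilradical $\fu_P=\operatorname{Lie}U_P$, and let $\rho_P\in\fz$ be their half-sum. A real point of $\fz$ is \emph{$P$-dominant} if it pairs nonnegatively with $\Sigma_P$. Every real point is $P$-dominant for some $P\in\cP(L)$. For $\chi\in\Lambda$, let $V(\chi)$ be the irreducible $G$-module with an extremal vector $v_\chi$ of weight $\chi$. The group $L$ acts on $v_\chi$ through $\chi$.

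The variety $X_P$ is quasi-affine, and it is a right $A$-torsor over $G/P$. A function has \emph{weight} $\chi$ if $f(xa)=\chi(a)f(x)$. The space $\C[X_P]_\chi$ is $V(\chi)^*$ if $\chi$ is $P$-dominant, and is zero otherwise. We study the $\Lambda$-graded domains
\[
D_P=D(X_P)=\bigoplus_\chi D_{P,\chi},\qquad C_P=\C[T^*X_P]=\bigoplus_\chi C_{P,\chi}.
\]
Principal symbols give an inclusion $\gr D_P\subset C_P$, and $D_P$ acts faithfully on $\C[X_P]$.

Put $\cU=U\fg\otimes S$. Differentiating the action of $G\times A$ gives a homomorphism $\cU\to D_{P,0}$. We shift it so that \emph{$s\in S$ acts on functions of weight $\lambda$ by $s(\lambda+\rho_P)$}. Its associated graded is pullback along the moment map, which up to a sign convention is
\[
(\mu_G,\mu_A):T^*X_P=G\times_{[P,P]}(\fz+\fu_P)\to\fg\times\fz,\qquad [g,z+u]\mapsto(\Ad_g(z+u),z).
\]

\begin{defn}
Let $P,Q\in\cP(L)$. A \emph{quantum intertwiner} is a $G\times A$-equivariant algebra isomorphism $D_P\to D_Q$ which commutes with the maps from $\cU$. A \emph{quasi-classical intertwiner} is a $G\times A$-equivariant algebra isomorphism $C_P\to C_Q$ which commutes with the maps from $\gr\cU$. We also view the latter as the push-forward along an isomorphism $\aff{T^*X_P}\to\aff{T^*X_Q}$ over $\fg\times\fz$.
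\end{defn}

\begin{thm}\label{main}
Let $P,Q\in\cP(L)$.
\begin{enumerate}
\item Intertwiners of both kinds exist, and those of each kind form an $A$-torsor.
\item One has $\gr D_P=C_P$.
\item A quantum intertwiner changes the order of all nonzero elements of $D_{P,\chi}$ by the same integer, which depends additively on $\chi$. Passing to symbols is a bijection from quantum to quasi-classical intertwiners. In particular, quasi-classical intertwiners are Poisson.
\end{enumerate}
\end{thm}

We treat the two cases together where possible. Thus $(R_P,\cU_R)$ denotes either $(D_P,\cU)$ or $(C_P,\gr\cU)$. For $s\in S$ and $d\in R_{P,\chi}$ we have $sd=ds^\chi$, where $s^\chi(z)=s(z+\chi)$ in the quantum case and $s^\chi=s$ in the quasi-classical case. We may therefore invert $S\setminus\{0\}$, which gives a graded domain
\[
\cB_P=\bigoplus_\chi\cB_{P,\chi},\qquad \cB_{P,\chi}=R_{P,\chi}\otimes_SK.
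\]

\subsection{Contents and symbols}

Let $Y_P=T^*X_P/A=G\times_P(\fz+\fu_P)$. The moment map induces a projective morphism $\pi_P:Y_P\to\fg\times\fz$. Let $\cL_\chi$ denote the line bundle on $G/P$ formed by the functions of weight $\chi$, and also its pullback to $Y_P$. Then $C_{P,\chi}=H^0(Y_P,\cL_\chi)$, and each $H^i(Y_P,\cL_\chi)$ is a finitely generated graded $\gr\cU$-module. Consequently $R_{P,\chi}$ is a finitely generated right $\cU_R$-module, and $R_{P,0}$ is a right Noetherian domain.

If $z\in\fz^{\reg}$, then $U_P$ acts simply transitively on $z+\fu_P$. Hence
\begin{equation}\label{jP}
j_P:G/L'\times\fz^{\reg}\longrightarrow\mu_A^{-1}(\fz^{\reg}),\qquad(g,z)\longmapsto[g,z]
\end{equation}
is a $G\times A$-equivariant isomorphism. At $z=0$ we use Richardson's theorem \cite[Ch.~7]{CM}: $P$ has an open orbit in $\fu_P$, and an element $e$ of this orbit, called a \emph{Richardson element}, satisfies $[\fp,e]=\fu_P$ and $\fg_e\subset\fp$. Moreover, $\pi_P^{-1}(e,0)$ is finite.

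Let $\Omega\subset G/P$ be a nonempty affine open set over which $X_P$ is trivial. Write $R(\Omega)$ for $D(\Omega)$ or $\C[T^*\Omega]$. The operators, or symbols, of weight $\chi$ on $\Omega\times A$ form the free right $S$-module $\chi\cdot(R(\Omega)\otimes S)$. We define the \emph{content} $\cont(d)\in K^\times/\C^\times$ of a nonzero $d\in\cB_{P,\chi}$ to be the greatest common divisor of its coordinates in a basis of this module.

\begin{lemma}\label{gauss}
The content does not depend on $\Omega$. For nonzero $d\in\cB_{P,\chi}$ and $d'\in\cB_{P,\psi}$,
\[
d\in R_P\iff\cont(d)\in S,\qquad\text{and}\qquad\cont(dd')=\cont(d)^\psi\cont(d').
\]
\end{lemma}

\begin{proof}
The content does not depend on the basis. If $\Omega'\subset\Omega$, a basis of $R(\Omega)$ extends to a basis of $R(\Omega')$, so the content does not depend on $\Omega$ either. The first assertion follows by covering $G/P$. The second is Gauss's lemma: $R(\Omega)\otimes S/(p)$ is a domain for every irreducible $p\in S$.
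\end{proof}

In particular $\{k\in K:dk\in R_P\}=\cont(d)^{-1}S$. Hence a $K$-linear isomorphism $\cB_{P,\chi}\to\cB_{Q,\chi}$ carries $R_{P,\chi}$ onto $R_{Q,\chi}$ if and only if it preserves contents.

\begin{lemma}\label{symbols}
If $\chi$ is $P$-dominant, then $\gr D_{P,\chi}=C_{P,\chi}$. For every $\chi\in\Lambda$, the space $\gr D_{P,\chi}$ contains a nonzero element of content $1$.
\end{lemma}

\begin{proof}
Let $\cD_\chi$ be the sheaf on $G/P$ of differential operators of weight $\chi$, and put $\cN=\bigoplus_{m\geq0}H^1(G/P,\cD_\chi^{\leq m})$. This is a graded right module over the Rees algebra of $\cU$, whose parameter we call $\hbar$. The symbol sequences give $\gr\cU$-linear maps
\[
C_{P,\chi}/\gr D_{P,\chi}\simeq\ker(\hbar|_{\cN}),\qquad\cN/\cN\hbar\hookrightarrow H^1(Y_P,\cL_\chi).
\]
By the graded Nakayama lemma, $\cN$ is finitely generated.

The canonical bundle of $Y_P$ is trivial, and $\pi_P$ is generically finite onto its image. If $\chi$ is $P$-dominant, then $\cL_\chi$ is globally generated. It is thus $\pi_P$-nef and $\pi_P$-big, and the relative Kawamata--Viehweg theorem \cite[Theorem~1-2-3]{KMM} gives $H^1(Y_P,\cL_\chi)=0$. So $\cN=0$, which proves the first claim.

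Now let $\chi$ be arbitrary, and let $e$ be a Richardson element. Since $\pi_P$ is finite over a neighborhood of $(e,0)$, some homogeneous $f\in\C[\fg\times\fz]$ with $f(e,0)\neq0$ annihilates $H^1(Y_P,\cL_\chi)$. A lift of $f$ to the Rees algebra maps $\cN$ into $\cN\hbar$. As $\cN$ is Noetherian, $\ker(\hbar)\cap\cN\hbar^k=0$ for some $k$. Therefore
\[
C_{P,\chi}f^k\subset\gr D_{P,\chi}.
\]
A symbol which is homogeneous along the cotangent fibers has homogeneous content. Since $f$ is nonzero at a point where $\mu_A=0$, its content is $1$. By \eqref{jP} we have $C_{P,\chi}\neq0$, so $C_{P,\chi}$ contains some $\sigma$ of content $1$. Then $\sigma f^k$ is the required element.
\end{proof}

\subsection{The generic fiber}

The next proposition adapts two classical ideas: the independence of induced ideals from the parabolic subgroup \cite{BJ}, and the separation of tensor products by the Casimir element \cite{BB}. In the quantum case we extend the order to $\cB_P$ by $\ord(ds^{-1})=\ord d-\deg s$.

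\begin{prop}\label{generic}
\leavevmode
\begin{enumerate}
\item The map $\cU_R\otimes_SK\to\cB_{P,0}$ is surjective, and its kernel does not depend on $P$. We may thus write $\cB_0=\cB_{P,0}$. In the quantum case, the order on $\cB_0$ does not depend on $P$.
\item One has $\cB_0^G=K$, and $\cB_0$ has no nonzero proper $G$-stable ideal.
\item Up to isomorphism, the $G$-equivariant $\cB_0$-bimodule $\cB_{P,\chi}$ does not depend on $P$.
\end{enumerate}
\end{prop}

\begin{proof}
In the quasi-classical case, \eqref{jP} identifies $\cB_P$ with $K[G/L']:=\C[G/L']\otimes K$. Over $\fz^{\reg}$, the map $\pi_P$ becomes $(gL,z)\mapsto(\Ad_gz,z)$. This is proper, injective and unramified, hence a closed embedding. All three statements follow. We turn to the quantum case.

\emph{Surjectivity.} Choose a graded $G$-stable subspace $E\subset\Sym\fg$ such that $E\otimes K\to K[G/L]$ is bijective, and lift it to $U\fg$ by symmetrization. If $\{u_i\}$ is a homogeneous basis of $E$ and $k_i\in K$, then the symbols of the terms of highest order in $\sum u_ik_i$ cannot cancel. Hence $E\otimes K\to\cB_{P,0}$ is injective, and the order on its image does not depend on $P$.

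For an irreducible $G$-module $V$, the module of covariants $\Hom_G(V,C_{P,0})$ is finitely generated over $C_{P,0}^G=S$. By Lemma~\ref{symbols} it is the associated graded of $\Hom_G(V,D_{P,0})$, so the two have the same rank. Thus $E\otimes K\to\cB_{P,0}$ is bijective. In particular $\cB_{P,0}^G=K$.

\emph{The kernel.} For $u\in\cU$, let $\tau(u)\in D_P$ be the image of the $G$-invariant component of $u$, which lies in $Z(U\fg)\otimes S$. The center $Z(U\fg)$ acts on $\C[X_P]_\lambda=V(\lambda)^*$ with Harish-Chandra parameter $-(z+\rho_L)$, where $z=\lambda+\rho_P$. So $\tau(u)$ is an element of $S$ which does not depend on $P$. Its value at $\lambda+\rho_P$ is the normalized trace of $u$ on $V(\lambda)^*$. The $P$-dominant weights are Zariski dense in $\fz$, and $U\fg$ surjects onto each $\operatorname{End}V(\lambda)^*$. It follows that
\[
\ker(\cU\to D_P)=\{u:\tau(uu')=0\text{ for all }u'\in\cU\}.
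\]
This proves (1). It also shows that a nonzero $G$-stable ideal of $\cB_0$ contains some $\tau(uu')\in K^\times$, which proves (2).

\emph{The bimodules.} Put $V=V(\chi)$. Consider the sheaf $V^*\otimes\cD_0$ on $G/P$, with the diagonal left action of $\fg$ and the right action of $\cD_0$. It has an equivariant filtration with quotients $(G\times_PE_\nu^*)\otimes\cD_0$, where $E_\nu$ runs over the irreducible $L$-constituents of $V$ and $\nu$ is the highest weight. A section of this quotient is determined by the operators $\cL_\lambda\to G\times_PE_{\nu+\lambda}^*$ which it induces for $\lambda\in\Lambda$. On the target, the Casimir element acts by $|\nu+\lambda+\rho|^2-|\rho|^2$, where $\rho=\rho_P+\rho_L$ and $|x|^2=(x,x)$. So it acts on the quotient as right multiplication by
\[
c_\nu(z)=|z+\nu+\rho_L|^2-|\rho|^2\in S.
\]

If $c_\nu=c_\chi$, then $\nu-\chi$ is orthogonal to $\fz$, so $|\nu|^2=|\chi|^2+|\nu-\chi|^2$. Since $\chi$ is extremal, this forces $\nu=\chi$. The constituent $E_\chi$ occurs exactly once, and its quotient is $\cL_\chi\otimes\cD_0=\cD_\chi$. Tensoring with $K$ and taking global sections, we identify $\cB_{P,\chi}$ with the generalized $c_\chi$-eigenspace of the Casimir element on $V^*\otimes\cB_0$.

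This description does not involve $P$. It respects the action of $G$, the left action of $\fg$ and the right action of $\cB_0$. The left action of $K$ is determined by $kd=dk^\chi$. Since $\fg$ and $K$ generate $\cB_0$, we obtain (3).
\end{proof}

By Lemma~\ref{symbols}, every $\cB_{P,\chi}$ is nonzero. So part (2) gives $\cB_{P,\chi}\cB_{P,-\chi}=\cB_0$; that is, $\cB_P$ is strongly graded. It follows that each $\cB_{P,\chi}$ is an invertible bimodule with no nonzero proper $G$-stable sub-bimodule, and that
\begin{equation}\label{strong}
\cB_{P,\chi}\otimes_{\cB_0}\cB_{P,\psi}\xrightarrow{\ \sim\ }\cB_{P,\chi+\psi}.
\end{equation}
A right $\cB_0$-linear endomorphism of $\cB_{P,\chi}$ is left multiplication by a unique element of $\cB_0$. Therefore
\begin{equation}\label{schur}
\operatorname{End}_{\cB_0}(\cB_{P,\chi})^G=K.
\end{equation}

\subsection{The intertwiners}

\begin{proof}[Proof of Theorem~\ref{main}]
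We write $\cont_P$ and $\cont_Q$ for the two contents.

\noindent\textbf{(1)} \emph{Weight zero.} The $\cU_R$-module $R_{P,0}$ is finitely generated. By Proposition~\ref{generic}, there is a nonzero $s\in S$ such that $sR_{P,0}$ lies in the image of $\cU_R$, and hence in $R_{Q,0}$. If $0\neq a\in R_{P,0}$, then $s\cont_Q(a)^n\in S$ for all $n\geq1$. So $\cont_Q(a)\in S$, and $a\in R_{Q,0}$. By symmetry $R_{P,0}=R_{Q,0}$. Call this ring $R_0$. The two contents then agree on $\cB_0$.

\noindent\textbf{(2)} \emph{Other weights.} Choose equivariant bimodule isomorphisms $\phi_\chi:\cB_{P,\chi}\to\cB_{Q,\chi}$, with $\phi_0$ the identity. Left multiplication by a nonzero element of $R_{P,-\chi}$ embeds $R_{P,\chi}$ as a right ideal of the right Ore domain $R_0$. Hence any nonzero $d,d'\in\cB_{P,\chi}$ satisfy $da=d'a'$ for some nonzero $a,a'\in R_0$. Then also $\phi_\chi(d)a=\phi_\chi(d')a'$.

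By Lemma~\ref{gauss}, the ratio $\cont_Q(\phi_\chi(d))/\cont_P(d)$ is therefore independent of $d$. Multiplying $\phi_\chi$ by an element of $K^\times$, we arrange that it is $1$. Then
\[
\phi_\chi(R_{P,\chi})=R_{Q,\chi}.
\]
In the quantum case, the same two relations show that $\ord\phi_\chi(d)-\ord d$ is independent of $d$.

\noindent\textbf{(3)} \emph{Products.} By \eqref{strong} and \eqref{schur}, there are $c(\chi,\psi)\in K^\times$ such that
\[
\phi_\chi(d)\phi_\psi(d')=\phi_{\chi+\psi}(dd')\,c(\chi,\psi)\qquad(d\in R_{P,\chi},\ d'\in R_{P,\psi}).
\]
Comparing contents gives $c(\chi,\psi)\in\C^\times$. By associativity, $c$ is a $2$-cocycle on $\Lambda$.

The cocycle is symmetric. This is clear in the quasi-classical case. In the quantum case, $[d,d']$ has lower order than $dd'$, so $\phi_{\chi+\psi}(dd')$ and $\phi_{\chi+\psi}(d'd)$ have the same principal symbol by step (2). The same holds for $\phi_\chi(d)\phi_\psi(d')$ and $\phi_\psi(d')\phi_\chi(d)$. Hence $c(\chi,\psi)=c(\psi,\chi)$.

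A symmetric cocycle on a lattice is a coboundary. After rescaling the $\phi_\chi$ by constants, their sum is an intertwiner.

\noindent\textbf{(4)} \emph{Uniqueness.} An intertwiner from $R_P$ to itself fixes $\cB_0$. By \eqref{schur}, it multiplies $\cB_{P,\chi}$ by some $k_\chi\in K^\times$. It preserves contents, so $k_\chi\in\C^\times$. The map $\chi\mapsto k_\chi$ is a homomorphism, that is, a point of $A$. This proves the first assertion of the theorem.

\noindent\textbf{(5)} \emph{Symbols.} Let $\cF$ be a quantum intertwiner and $\phi$ a quasi-classical one. By step (2), $\cF$ shifts the order on $D_{P,\chi}$ by a constant, which is additive in $\chi$ because $\cF$ is multiplicative. So $\cF$ induces an equivariant $\gr\cU$-linear Poisson isomorphism $\gr\cF:\gr D_P\to\gr D_Q$.

The space $\gr D_{P,\chi}\otimes_SK$ is a nonzero $G$-stable submodule of $C_{P,\chi}\otimes_SK$, so the two are equal. By \eqref{schur}, $\gr\cF=k\phi$ on $\gr D_{P,\chi}$ for some $k\in K^\times$. Applying this to the element of content $1$ from Lemma~\ref{symbols} gives $k\in S$. The same argument for $\cF^{-1}$ gives $k^{-1}\in S$. Thus $k$ is constant, and
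\[
\phi(\gr D_{P,\chi})=\gr D_{Q,\chi}.
\]

Given $P$ and $\chi$, choose $Q$ so that $\chi$ is $Q$-dominant. Then $\gr D_{Q,\chi}=C_{Q,\chi}$ by Lemma~\ref{symbols}, and hence $\gr D_{P,\chi}=C_{P,\chi}$. This is the second assertion. Finally, $\cF\mapsto\gr\cF$ is now a map of $A$-torsors, so it is bijective.
\end{proof}

\subsection{A closed formula}

Let $H$ be a wall, and let $G_H$ be its centralizer in $G$. Then $P_H=P\cap G_H$ is a maximal parabolic subgroup of $G_H$ with Levi subgroup $L$. Let $\fn$ be the nilradical of its Lie algebra $\fp_H$. Choose a Richardson element $e\in\fn$ and an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fg_H$. Since $2e\in[\fp_H,e]$, and $\fp_H$ contains the centralizer of $e$ in $\fg_H$, we have $h\in\fp_H$. So $h$ integrates to a cocharacter $t\mapsto h(t)$ of $P_H$.

\begin{defn}\label{gamma}
Let $\gamma_{P,H}\in X_*(A)$ be the image of this cocharacter under $P_H\to A$.
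\end{defn}

Richardson elements are conjugate under $P_H$. The triples through $e$ are conjugate under the identity component of its centralizer, which lies in $P_H$. Hence $\gamma_{P,H}$ is independent of the choices. It depends only on the side of $H$ on which $P$ lies. A Chevalley involution of $G_H$ exchanges the two sides and inverts $A$. So, if $\cH(P,Q)$ denotes the set of walls separating $P$ and $Q$,
\begin{equation}\label{flip}
\tfrac12(\gamma_{Q,H}-\gamma_{P,H})=\begin{cases}\gamma_{Q,H}&\text{if }H\in\cH(P,Q),\\0&\text{otherwise.}\end{cases}
\end{equation}

As a linear form on $\fz$, the cocharacter $\gamma_{P,H}$ is an equation of $H$. It vanishes on $H$ because $h\in[\fg_H,\fg_H]$. To see that it is nonzero, take $\chi$ in the open chamber of $P$, so that $ev_\chi=0$. If $\langle\chi,\gamma_{P,H}\rangle=0$, then $fv_\chi=0$. This gives $f\in\fp$ and $h=[e,f]\in\fu_P$, which is absurd.

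\begin{thm}\label{formula}
Fix a linear equation $\ell_H$ of each wall $H$. The map
\begin{equation}\label{closed}
j_P(g,z)\longmapsto j_Q\Big(g\prod_{H\in\cH(P,Q)}\gamma_{Q,H}(\ell_H(z)),\ z\Big)
\end{equation}
extends to a quasi-classical intertwiner $\Phi(P,Q)$. Let $\cF(P,Q)$ be the quantum intertwiner with this symbol. It raises the order on $D_{P,\chi}$ by $\sum_{H\in\cH(P,Q)}\langle\chi,\gamma_{P,H}\rangle$. For $P,Q,Q'\in\cP(L)$,
\[
\Phi(Q,Q')\Phi(P,Q)=\Phi(P,Q'),\qquad\cF(Q,Q')\cF(P,Q)=\cF(P,Q').
\]
\end{thm}

\begin{proof}
For $\chi\in\Lambda$, define $F_\chi:G/L'\times\fz^{\reg}\to V(\chi)$ by $F_\chi(g,z)=gv_\chi$. Regard it as a rational map on $T^*X_P$, and let $n_{P,H}\in\Z$ be the order of its pole along $\mu_A^{-1}(H)$. Since $V(\chi)$ is irreducible, all nonzero coordinates of $F_\chi$ have this pole order. So the coordinates of
\[
F^P=F_\chi\prod_H\ell_H^{\,n_{P,H}}
\]
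have content $1$.

Let $\Phi$ be any quasi-classical intertwiner. By \eqref{schur}, the pullback $\Phi^*$ multiplies $K[G/L']_\chi$ by some $k_\chi\in K^\times$. It preserves contents, so $\Phi^*F^Q\in\C^\times F^P$. Hence $k_\chi$ is a constant multiple of $\prod_H\ell_H^{\,n_{P,H}-n_{Q,H}}$. We claim that
\begin{equation}\label{invariant}
2n_{P,H}+\langle\chi,\gamma_{P,H}\rangle=2n_{Q,H}+\langle\chi,\gamma_{Q,H}\rangle.
\end{equation}
Granting this, \eqref{flip} shows that $\Phi$ is given by \eqref{closed} up to an element of $A$. Transitivity of the $\Phi(P,Q)$ also follows from \eqref{flip}. The assertions about $\cF(P,Q)$ then follow from Theorem~\ref{main}(3).

To prove \eqref{invariant}, we first reduce to $G=G_H$. Let $\fz_H$ be the complement in $\fz$ of the walls other than $H$, and let $z\in\fz_H$. The semisimple part of an element of $z+\fu_P$ is $U_P$-conjugate to $z$, and likewise for $P_H$. Moreover, the centralizer of $z$ lies in $G_H$. It follows that
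\[
G\times_{[P_H,P_H]}(\fz_H+\fn)\longrightarrow\mu_A^{-1}(\fz_H)
\]
is bijective, and hence an isomorphism of smooth varieties. The source is induced from an open subset of $T^*(G_H/[P_H,P_H])$. Also, $v_\chi$ is an extremal vector of the irreducible $G_H$-module which it generates. So $n_{P,H}$ is the same for $G$ and for $G_H$.

Assume now that $G=G_H$, so that $H$ is the center of $\fg$. The regular map $F^P[g,x]$ is homogeneous of degree $n_{P,H}$ in $x$, and is unchanged when $x$ is translated by $H$. It satisfies $F^P[gp,x]=\chi(p)F^P[g,\Ad_px]$ for $p\in P$. Each of these properties can be checked on the image of $j_P$. If $z_0\in H$ and $(e,h,f)$ is as above, they give
\[
h(t)F^P[1,z_0+e]=\chi(h(t))F^P[1,z_0+t^2e]=t^{\,2n_{P,H}+\langle\chi,\gamma_{P,H}\rangle}F^P[1,z_0+e].
\]
Thus the left side of \eqref{invariant} has the following description. Take a general point $y$ of the divisor $\mu_A^{-1}(H)$, and any $\mathfrak{sl}_2$-triple through the nilpotent part of $\mu_G(y)$. Then it is the eigenvalue of the neutral element on the nonzero vector $F^P(y)$.

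Since $\Phi^*$ preserves contents, it identifies the valuations of the two $A$-stable divisors $\mu_A^{-1}(H)$ in $T^*X_P$ and $T^*X_Q$. So $\Phi$ maps a general point of the first to a general point of the second. It preserves $\mu_G$, and $\Phi^*F^Q\in\C^\times F^P$. This proves \eqref{invariant}.
\end{proof}

\section{The Coxeter Relations}

Fix simple roots $\Pi$, and let $W$ be the Weyl group. For $I\subset\Pi$, let $P_I$, $L_I$ and $A_I$ be the standard parabolic subgroup, its Levi subgroup and the abelianization. Consider the groupoid whose objects are the subsets of $\Pi$ in one $W$-conjugacy class, and whose morphisms $w:I\to J$ are the $w\in W$ with $w(I)=J$. The automorphism group of $I$ is $W(L_I)\simeq N_G(L_I)/L_I$. For $\SL_n$, this is the groupoid of the action of $S_k$ on the orderings of $k$ block sizes.

For $n\in G$, the translation $g\mapsto gn^{-1}$ induces an isomorphism
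\[
r_n:T^*X_Q\to T^*X_{nQn^{-1}},\qquad[g,x]\mapsto[gn^{-1},\Ad_nx].
\]
Let $n_w\in N_G(T)$ be the Tits representative of $w$ \cite{Ti}. The element $t(y,w)=n_{yw}^{-1}n_yn_w\in T$ has square $1$, and it is trivial if $\ell(yw)=\ell(y)+\ell(w)$.

For $w:I\to J$, put $P_w=n_w^{-1}P_Jn_w\in\cP(L_I)$. A \emph{$w$-intertwiner} is an intertwiner from $P_I$ to $P_w$, followed by $r_{n_w}$. Equivalently, it is a $G$-equivariant isomorphism $\aff{T^*X_{P_I}}\to\aff{T^*X_{P_J}}$ which preserves $\mu_G$ and transforms $\mu_A$ and the torus action by $w$. We say that \emph{the Coxeter relations can be satisfied} if one can choose a $w$-intertwiner for each $w$, compatibly with composition. By Theorem~\ref{main}(3), everything in this section applies equally to the quantum intertwiners.

Let $\Phi^\circ(P,Q)$ be given by \eqref{closed} with $\ell_H(z)=\langle z,\gamma_{Q,H}\rangle$. This normalization involves no choices, so it is compatible with the maps $r_n$. Put
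\[
\Psi_w=r_{n_w}\circ\Phi^\circ(P_I,P_w).
\]

\begin{thm}\label{coxeter}
\leavevmode
\begin{enumerate}
\item For $w:I\to J$ and $y:J\to J'$, one has $\Psi_y\Psi_w=\Psi_{yw}\circ\theta(y,w)$, where
\[
\theta(y,w)=t(y,w)\prod_{H\in\cH(P_I,P_w)\cap\cH(P_w,P_{yw})}\gamma_{P_I,H}(-1)\ \in A_I.
\]
This element has square $1$. It is trivial if $\ell(yw)=\ell(y)+\ell(w)$, so the $\Psi_w$ satisfy the braid relations.
\item The Coxeter relations can be satisfied if and only if the class of $\theta$ in $H^2(W(L_I),A_I)$ vanishes.
\item This class vanishes if the moment map $T^*(G/P_I)\to\fg$ has odd degree onto its image. In particular, it vanishes in type $A$ and for Borel subgroups.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Moving $r_{n_w}$ to the left gives
\[
\Psi_y\Psi_w=r_{n_yn_w}\,\Phi^\circ(P_w,P_{yw})\,\Phi^\circ(P_I,P_w).
\]
A wall which is crossed once contributes the same factor as it does to $\Phi^\circ(P_I,P_{yw})$. A wall which is crossed twice contributes
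\[
\gamma(\langle z,\gamma\rangle)\,\gamma(-\langle z,\gamma\rangle)^{-1}=\gamma(-1),\qquad\gamma=\gamma_{P_I,H}.
\]
This proves the formula. A wall crossed twice comes from a root $\beta>0$ with $w\beta<0$ and $yw\beta>0$. There is no such root when the lengths add.

(2) The $w$-intertwiners with $w\in W(L_I)$ form an extension
\[
1\to A_I\to\widetilde W\to W(L_I)\to1
\]
with factor set $\theta$. A compatible choice splits this extension. Conversely, suppose that a splitting is given. For each $J\neq I$, choose one morphism $I\to J$ and one intertwiner over it. Transporting the splitting along these gives a compatible choice on the whole groupoid.

(3) Put $P=P_I$, and let $e\in\fu_P$ be a Richardson element. The map $\pi_P$ is finite over a principal affine neighborhood of $(e,0)$. The preimage of this neighborhood in $T^*X_P$ is affine, so it equals the preimage in $\aff{T^*X_P}$. Hence the fiber of $\aff{T^*X_P}$ over $(e,0)$ consists of an odd number of free $A_I$-orbits.

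The group $\widetilde W$ preserves this fiber, and a Sylow $2$-subgroup $\Gamma\subset W(L_I)$ fixes one of the orbits. In the preimage of $\Gamma$, the stabilizer of a point of that orbit maps isomorphically onto $\Gamma$. So the class of $\theta$ restricts to zero on $\Gamma$, and is therefore killed by the odd number $[W(L_I):\Gamma]$. By (1) it is also killed by $2$.

For a Borel subgroup the moment map is birational. The same holds in type $A$, because centralizers in $\mathrm{GL}_n$ are connected.
\end{proof}

For a Borel subgroup, the computation in (1) is the one underlying the $a$-data of Langlands and Shelstad \cite[\S2]{LSh}. A nonzero class is exhibited in Section~\ref{spinsection}.

\begin{remark}\label{poisson}
Suppose that $G$ is semisimple. Then every $G$-equivariant Poisson isomorphism $\Psi$ which transforms the torus action by $w$ is a $w$-intertwiner. Indeed, $\mu_G\Psi-\mu_G$ is a $G$-invariant constant, so it is zero. Likewise $\mu_A\Psi=w\mu_A+c$ for a constant $c$, and the identity $|\mu_G|^2=|\mu_A|^2$ forces $c=0$.
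\end{remark}

\section{The \texorpdfstring{$b$}{b}-Function and the Ring of Differential Operators}

Let $\chi$ be $P$-dominant, and put $V=V(\chi)$. Choose dual bases $\{x_i\}$ of $\C[X_P]_\chi=V^*$ and $\{x_i^{\op}\}$ of $\C[X_{P^{\op}}]_{-\chi}\simeq V$. Define
\[
\partial_i=\cF(P^{\op},P)(x_i^{\op})\in D_{P,-\chi},\qquad b_{P,\chi}=\sum_ix_i\partial_i\in D_{P,0}^G=S.
\]
The $\partial_i$ commute with one another and have content $1$.

For $\beta\in\Sigma_P$ and $n\geq1$, put
\[
m(\beta,n)=\prod_{\alpha\in\Sigma_L^+}\frac{\langle\rho_L-n\beta,\alpha^\vee\rangle}{\langle\rho_L,\alpha^\vee\rangle}\in\Z,
\]
and consider the formal product
\[
\Delta(z)=\prod_{\beta\in\Sigma_P}\prod_{n\geq1}\big(\langle z+\rho_L,\beta^\vee\rangle-n\big)^{m(\beta,n)}.
\]
An irreducible $p\in S$ is proportional to only finitely many of the factors, so it has a well-defined exponent in $\Delta$.

\begin{thm}\label{bfunction}
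Up to a nonzero constant,
\[
b_{P,\chi}(z)=\Delta(z)/\Delta(z-\chi),
\]
in the sense that every irreducible $p\in S$ has the same exponent on both sides. Moreover, $b_{P,\chi}(z)\neq0$ whenever $-\operatorname{Re}z$ is $P$-dominant.
\end{thm}

\begin{proof}
\noindent\textbf{(1)} \emph{Verma modules.} For $\psi\in\Lambda$, let $M(z+\psi)=U\fg\otimes_{U\fp}S$, where $\fp$ acts on $S$ through the character $z+\psi-\rho_P$. Thus $M(z)=U\fg/U\fg[\fp,\fp]$ is the module of distributions supported at the base point of $X_P$. Invariant differential operators on a homogeneous space correspond, by transposition, to homomorphisms of such modules. For finite-dimensional $G$-modules $E$ and $E'$, this gives an $S$-linear bijection
\[
(\Hom(E,E')\otimes D_{P,\psi})^G\simeq\Hom_{\cU}(E'^*\otimes M(z+\psi),\,E^*\otimes M(z)).
\]
After the evident shift of $z$, the families $\{x_i\}$ and $\{\partial_i\}$ correspond to homomorphisms
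\[
M(z)\xrightarrow{\ \iota\ }V\otimes M(z-\chi)\xrightarrow{\ \delta\ }M(z),\qquad\iota(1)=v_\chi\otimes1,\qquad\delta\iota=b_{P,\chi}.
\]
Since the $\partial_i$ have content $1$, the map $\delta$ is nonzero modulo every irreducible $p$.

All these modules carry contravariant forms, normalized on the highest weight vectors and nondegenerate over $K$. The map $\iota$ is an isometry, so its adjoint over $K$ satisfies $\iota^*\iota=1$. By Theorem~\ref{main}(2), the rank of $(V^*\otimes D_{P,-\chi})^G$ is $\dim_K(V^*\otimes K[G/L']_{-\chi})^G=1$. Therefore
\begin{equation}\label{adjoint}
\delta=b_{P,\chi}\,\iota^*.
\end{equation}

\noindent\textbf{(2)} \emph{The length of the Jantzen filtration.} Fix an irreducible $p$, and localize at $(p)$. Put $M=M(z)$ and $\overline M=M/pM$. Let $M^\#\subset M\otimes K$ be the dual lattice, taken in each weight space. The Jantzen submodule $\overline M^{\,i}$ is the image of $M\cap p^iM^\#$ in $\overline M$.

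Choose a central cocharacter $\zeta$ of $L$ which is positive on $\Sigma_P$. Grade $\overline M$ by $-\zeta$, with the generator in degree $0$, and form Hilbert series in $q\in(0,1)$ over the residue field. Over this field, $\overline M$ is free of rank one over the domain $U\fu_{P^{\op}}$. So a nonzero submodule $J$ contains a shifted copy of this domain, and
\begin{equation}\label{big}
\lim_{q\to1}\Hilb(J)/\Hilb(\overline M)=1.
\end{equation}

We now use Jantzen's determinant formula \cite[Satz~2]{Ja}; see also \cite[Theorem~1]{OY}. It says that, up to a nonzero constant, the determinant of the form in weight $z-\rho_P-\eta$ is
\[
\prod_{\beta\in\Sigma_P}\prod_{n\geq1}(\langle z+\rho_L,\beta^\vee\rangle-n)^{a(\beta,n,\eta)}.
\]
Here $a(\beta,n,\eta)$ is the coefficient of $e^{-\eta}$ in $\ch_L(-n\beta)\cdot\ch U\fu_{P^{\op}}$, and $\ch_L(\nu)$ is the virtual character of $L$ given by Weyl's formula. The virtual dimension of $\ch_L(-n\beta)$ is $m(\beta,n)$. Taking $p$-adic valuations, we get
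\[
\sum_{i\geq1}\Hilb(\overline M^{\,i})/\Hilb(\overline M)=\sum_{(\beta,n)}m(\beta,n)\,q^{n\langle\beta,\zeta\rangle},
\]
where the right side runs over the factors proportional to $p$. Let $q\to1$. By \eqref{big}, the number of $i\geq1$ with $\overline M^{\,i}\neq0$ is finite, and equals the exponent $N$ of $p$ in $\Delta(z)$. Equivalently, $N\geq0$ is the unique integer such that
\begin{equation}\label{depth}
p^NM^\#\subset M\qquad\text{and}\qquad p^NM^\#\not\subset pM.
\end{equation}
The same holds for $M_1=M(z-\chi)$ and the exponent $N_1$ of $p$ in $\Delta(z-\chi)$.

\noindent\textbf{(3)} \emph{Comparison.} The component of $\iota$ along $v_\chi$ is the identity of $U\fu_{P^{\op}}\otimes S$. So $\iota$ is a split injection of $S$-modules, and $\iota^*(V\otimes M_1^\#)=M^\#$. By \eqref{adjoint},
\[
\delta(V\otimes p^{N_1}M_1^\#)=b_{P,\chi}\,p^{N_1}M^\#.
\]
The left side lies in $M$. We claim that it does not lie in $pM$. Otherwise the reduction of $\delta$ would factor through $V\otimes(\overline M_1/J)$, where $J\neq0$ is the image of $p^{N_1}M_1^\#$. By \eqref{big}, the Hilbert series of this quotient is negligible compared with $\Hilb(\overline M)$ as $q\to1$. But the image of $\delta$ is a nonzero submodule of $\overline M$, which contradicts \eqref{big}. So \eqref{depth} shows that the exponent of $p$ in $b_{P,\chi}$ is $N-N_1$.

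\noindent\textbf{(4)} \emph{Zeros.} We use the standard Casimir estimate for the weakly fair range; compare \cite{Vo}. If $p$ divides $b_{P,\chi}$, then $N>0$. So $\overline M$ has a nonzero proper submodule, and hence a highest weight vector of weight $z-\rho_P+\eta$. Here $\eta$ is a nonzero sum of roots in $-\Sigma_P$, and it is dominant for $L$. Comparing Casimir eigenvalues shows that $p$ divides
\[
2(z,\eta)+2(\rho_L,\eta)+|\eta|^2.
\]
This polynomial has positive real part when $-\operatorname{Re}z$ is $P$-dominant.
\end{proof}

Use the maps $\cF(P,Q)$ to identify all the $D_Q$, for $Q\in\cP(L)$, with one algebra $D$.

\begin{thm}\label{structure}
\leavevmode
\begin{enumerate}
\item The algebra $D$ is a simple Noetherian domain.
\item It is generated by $\fg$, $\fa$ and the subalgebras $\C[X_Q]$, for $Q\in\cP(L)$.
\item If a right $D$-module $E$ satisfies $E\otimes_{\C[X_Q]}\mathcal O_{X_Q}=0$ for all $Q\in\cP(L)$, then $E=0$.
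\end{enumerate}
\end{thm}

\begin{proof}
Choose any $Q$-dominant weight $\chi_Q$ for each $Q$. By Theorem~\ref{bfunction}, the polynomials $b_{Q,\chi_Q}$ have no common zero, so
\begin{equation}\label{unit}
\sum_Qb_{Q,\chi_Q}S=S.
\end{equation}

(1) The algebra $\gr D_P=C_P$ is finitely generated by \cite[Corollary~1.3]{FL}, so $D$ is Noetherian. Let $J$ be a nonzero ideal. Taking repeated commutators with functions, we see that $J\cap\C[X_Q]\neq0$ for every $Q$. This intersection is $\fg$-stable, and $\C[X_Q]$ is multiplicity-free. So $J$ contains some $\C[X_Q]_{\chi_Q}$, and hence contains $b_{Q,\chi_Q}$. By \eqref{unit}, $J=D$.

(2) and (3). Let $D'$ be the subalgebra generated as in (2). For each $Q$, fix $\lambda_Q\in\Lambda$ in the open chamber of $Q$. Suppose that an element $v$ of a right $D'$-module is killed by a power of each $x\in\C[X_Q]_{\lambda_Q}$, for every $Q$. The irreducible module $\C[X_Q]_{k\lambda_Q}$ is spanned by the monomials of degree $k$ in a basis of $\C[X_Q]_{\lambda_Q}$. So it kills $v$ for large $k$, and then $vb_{Q,k\lambda_Q}=0$. By \eqref{unit}, $v=0$.

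The open sets $\{x\neq0\}\subset X_Q$ are affine, because $\cL_{\lambda_Q}$ is ample. So the preceding argument applies to every element of the module $E$ in (3). Since $\fg$ spans the tangent bundle of $X_Q$, the ring of differential operators on $\{x\neq0\}$ is $U\fg\cdot\C[X_Q][x^{-1}]$. Hence each $d\in D$ satisfies $dx^k\in D'$ for large $k$. The argument therefore applies to $D/D'$ as well, which proves (2).
\end{proof}

\section{Nonisomorphic Varieties with Isomorphic Rings of Differential Operators}\label{noniso}

The variety $\aff{X_P}$ is normal, and the complement of $X_P$ in it has codimension at least $2$. Its ring of Grothendieck differential operators is therefore $D_P$.

\begin{cor}
For every $r\geq1$, there are $r+1$ pairwise nonisomorphic normal affine varieties whose rings of differential operators are isomorphic, simple and Noetherian.
\end{cor}

\begin{proof}
For $0\leq j\leq r$, let $P_j\subset\SL_{4r}$ have $j$ blocks of size $1$, then one block of size $2r$, then $2r-j$ blocks of size $1$. The Levi subgroups are conjugate, so Theorems~\ref{main} and~\ref{structure} apply. By the proof of \cite[Corollary~4.3]{GS}, the largest dimension of a Zariski tangent space of $\aff{X_{P_j}}$ is
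\[
\sum_{i=1}^{j}\binom{4r}{i}+\sum_{i=1}^{2r-j}\binom{4r}{i}.
\]
This number is strictly decreasing for $0\leq j\leq r$.
\end{proof}

The hypothesis on the Levi subgroups in our main theorem cannot be weakened.

\begin{cor}
Let $P$ and $Q$ be any parabolic subgroups of $G$. Then $\aff{T^*X_P}$ and $\aff{T^*X_Q}$ are isomorphic as $G$-varieties if and only if $P$ and $Q$ have conjugate Levi subgroups.
\end{cor}

\begin{proof}
Sufficiency is Theorem~\ref{main}. By \eqref{jP}, the generic stabilizer in $\aff{T^*X_P}$ is conjugate to $L'$. A torus which contains $Z(L)^\circ$ and centralizes $L'$ is central in $L$. So $Z(L)^\circ$ is a maximal torus of the centralizer of $L'$, and $L'$ determines $L$ up to conjugacy.
\end{proof}

\section{Examples}

\subsection{The example of \texorpdfstring{$\SL_n$}{SLn}}

A wall corresponds to a pair of blocks, of sizes $a$ and $b$. A Richardson element for this wall is an $a\times b$ matrix of rank $\min(a,b)$. Identify $A$ with a subtorus of $(\C^\times)^k$ by the determinants of the $k$ blocks. Then $\gamma_{P,H}(t)$ has entry $t^{\min(a,b)}$ at the block which comes first in $P$, entry $t^{-\min(a,b)}$ at the other block, and $1$ elsewhere.

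The reflection functors of \cite{GS} are equivariant by \cite[Propositions~2.18 and~2.19]{GS}. Their defining condition (C3) shows that they preserve $\mu_G$ and transform $\mu_A$ by the exchange of blocks. They are thus $w$-intertwiners, and agree with the $\Psi_w$ up to elements of $A$. In particular, they are Poisson, and they lift to isomorphisms of rings of differential operators which satisfy the same relations.

\subsection{Failure of the Coxeter relations for \texorpdfstring{$\Spin_7$}{Spin7}}\label{spinsection}

Let $G=\Spin_7$, with roots $\pm\varepsilon_i\pm\varepsilon_j$ and $\pm\varepsilon_i$. Let $I=\{\varepsilon_1-\varepsilon_2\}$ and $P=P_I$, so that $\fz=\{(a,a,b)\}$. The element $w=-s_{\varepsilon_1-\varepsilon_2}$ is an involution in $W(L_I)$. It acts on $A$ by inversion, and $P_w=P^{\op}$. The spin weight $\omega=(\frac12,\frac12,\frac12)$ lies in $\Lambda$.

\begin{prop}\label{spin}
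The square of every $w$-intertwiner acts by $-1$ on $C_{P,\omega}$. Hence the Coxeter relations cannot be satisfied.
\end{prop}

\begin{proof}
Since $w$ inverts $A$, all $w$-intertwiners have the same square. Let $n\in N_G(T)$ be the image of the standard Weyl element of a principal $\SL_2$. It represents $-1\in W$, and $n^2=(2\rho^\vee)(-1)$. As $n\in n_wL_I$, the map $\Psi=r_n\circ\Phi(P,P^{\op})$ is a $w$-intertwiner. Write $c(z)$ for the product in \eqref{closed}. In the coordinates \eqref{jP} we have $\Psi(g,z)=(gc(z)n^{-1},-z)$. So $\Psi^2$ is the action of
\[
c(z)c(-z)^{-1}n^{-2}=(2\rho^\vee)(-1)\prod_H\gamma_{P,H}(-1)\in A.
\]

There are four walls. For each of them, the root $\beta$ listed below satisfies $[\fp_H,\fg_\beta]=\fn$. A root vector for $\beta$ is thus a Richardson element, and $\gamma_{P,H}$ is the image of $\beta^\vee$.
\[
\begin{array}{c|c|c|c}
H&\text{roots of }\fn&\beta&\langle\omega,\beta^\vee\rangle\\\hline
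a=0&\varepsilon_1,\ \varepsilon_2,\ \varepsilon_1+\varepsilon_2&\varepsilon_1&1\\
b=0&\varepsilon_3&\varepsilon_3&1\\
a+b=0&\varepsilon_1+\varepsilon_3,\ \varepsilon_2+\varepsilon_3&\varepsilon_1+\varepsilon_3&1\\
a-b=0&\varepsilon_1-\varepsilon_3,\ \varepsilon_2-\varepsilon_3&\varepsilon_1-\varepsilon_3&0
\end{array}
\]
Finally $2\rho^\vee=(6,4,2)$, so $\langle\omega,2\rho^\vee\rangle=6$. Therefore $\omega(\Psi^2)=(-1)^{6+3}=-1$.
\end{proof}

By Remark~\ref{poisson}, no system of equivariant Poisson isomorphisms satisfies the Coxeter relations in this example.

\subsection{A quadric cone}\label{quadric}

Let $G=\Spin_5$, and let $L$ have roots $\pm\varepsilon_2$. Then $X_P$ is the punctured quadric cone in $\C^5$. Take $\chi=\varepsilon_1$, and write $z+\rho_L=(z,\frac12)$. We have $m(\varepsilon_1,n)=1$ and $m(\varepsilon_1\pm\varepsilon_2,n)=1\mp2n$, so
\[
\Delta(z)=\prod_{n\geq1}(2z-n)\,(z+\tfrac12-n)^{1-2n}\,(z-\tfrac12-n)^{1+2n}.
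\]
The exponent is $1$ at $z=1,\frac32,2,\frac52,\dots$ and $0$ elsewhere. In terms of the Euler operator $\mathsf E=z-\frac32$, Theorem~\ref{bfunction} gives, up to a constant,
\[
b_{P,\chi}=(z-1)(z-\tfrac32)=\mathsf E(\mathsf E+\tfrac12).
\]
So the $\partial_i$ have order $2$. This agrees with Theorem~\ref{formula}, since $\gamma_{P,H}=\varepsilon_1^\vee$. They are the familiar second-order operators on the cone; compare \cite{LSS}.

The normalizing factors of \cite{BK} are instead read off from the action of a principal $\mathfrak{sl}_2$ of the dual Levi subgroup on the dual nilradical. Here there are two constituents, in degrees $1$ and $2$, and the recipe of \cite[\S2.1]{Hsu} attaches to them a polynomial of degree $3$. Outside type $A$, the normalization forced by Theorem~\ref{main} should therefore not be assumed to coincide with the analytic one.

\end{document}
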